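\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\cF{\mathcal{F}}
\def\SM{\mathit{SMALL}}
\newcommand{\hnm}[1]{H_{n,m}^{(\delta\geq#1)}}
\newcommand{\brac}[1]{\left(#1\right)}

\begin{document}
\title{Perfect matchings in random hypergraphs with minimum degree at least $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Shamir's problem for the random $r$-uniform hypergraph $\hnm{k}$ with $n$ vertices and $m$ edges, conditioned to have minimum degree at least $k$. Here $r\geq3$ is fixed and divides $n$. For $m=\frac{n}{2r}(\log n+2\log\log n+c_n)\geq n$ we show that
\[
\lim_{n\to\infty}\Pr(\hnm{1}\text{ has a perfect matching})=\begin{cases}0&c_n\to-\infty,\\e^{-(r-1)^2e^{-c}/8}&c_n\to c,\\1&c_n\to\infty.\end{cases}
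\]
For $k\geq2$ we find the limit whenever $m/n$ exceeds a constant. It is an explicit function of the average degree when $k=2$, and it is one when $k\geq3$.
\end{abstract}

\section{Introduction}
Fix $r\geq3$, let $n$ range over multiples of $r$, and write $H_{n,m}$ for a uniformly random $r$-uniform hypergraph on $[n]$ with $m$ edges. Shamir's problem asks when $H_{n,m}$ has a perfect matching. Johansson, Kahn and Vu \cite{JKV} showed that $O(n\log n)$ edges suffice w.h.p. Kahn \cite{K} then proved a hitting time theorem which gives, for $m=\frac nr(\log n+c_n)$,
\begin{equation}\label{kahn}
\lim_{n\to\infty}\Pr(H_{n,m}\text{ has a perfect matching})=\begin{cases}0&c_n\to-\infty,\\e^{-e^{-c}}&c_n\to c,\\1&c_n\to\infty.\end{cases}
\end{equation}
This answer is dictated by isolated vertices. It leaves open how many edges are needed once they are ruled out, a question that was answered for graphs in 1985 \cite{BF}. Let $\hnm{k}$ be $H_{n,m}$ conditioned to have minimum degree at least $k$.

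\begin{theorem}\label{th1}
If $m=\frac{n}{2r}(\log n+2\log\log n+c_n)\geq n$ then
\begin{equation}\label{main}
\lim_{n\to\infty}\Pr(\hnm{1}\text{ has a perfect matching})=\begin{cases}0&c_n\to-\infty,\\e^{-(r-1)^2e^{-c}/8}&c_n\to c,\\1&c_n\to\infty.\end{cases}
\end{equation}
\end{theorem}
So the conditioning halves the threshold. The obstruction behind \eqref{main} is a {\em cherry}: two intersecting edges, each containing a vertex of degree one. When such vertices are also forbidden, the logarithm disappears.

\begin{theorem}\label{th2}
For each $k\geq2$ there is $d_0=d_0(r,k)$ such that the following hold when $rm/n\geq d_0$.
\begin{enumerate}[(a)]
\item Let $k=2$ and $rm/n\to d<\infty$. Define $z>0$ by $z(e^z-1)/(e^z-1-z)=d$, and put $\theta=(r-1)z/(e^z-1)$. Then
\[
\lim_{n\to\infty}\Pr(\hnm{2}\text{ has a perfect matching})=e^{\theta/2}\brac{\frac{1-\theta}{1+\theta}}^{1/4}.
\]
\item If $k\geq3$, or if $k=2$ and $m/n\to\infty$, then $\hnm{k}$ has a perfect matching w.h.p.
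\end{enumerate}
\end{theorem}
The obstruction in (a) is an odd ring. A {\em ring} of length $j$ consists of distinct vertices $v_1,\ldots,v_j$ of degree two such that the edges at $v_i$ are $e_i$ and $e_{i+1}$, with $e_{j+1}=e_1$. A perfect matching contains exactly one of $e_i,e_{i+1}$ for each $i$, which is impossible for odd $j$.

Both theorems rest on a result about adding random edges to a fixed hypergraph $G$. Consider a game in which a player builds a matching of $G$. In each round an adversary names an uncovered vertex, and the player must extend the matching by an edge containing it. Call $G$ {\em $h$-coverable} if the player has a strategy that does not fail in the first $h$ rounds.

\begin{theorem}\label{th3}
For each $\varepsilon>0$ there is $C=C(r,\varepsilon)$ such that if $G$ is an $\varepsilon n$-coverable $r$-uniform hypergraph on $[n]$, then w.h.p. the union of $G$ and $Cn$ independent uniformly random $r$-sets has a perfect matching.
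\end{theorem}

\subsection{Previous work}
For graphs, Bollob\'as and Frieze \cite{BF} proved the case $r=2$ of \eqref{main}. Frieze and Pittel \cite{FP} showed that with minimum degree two the only likely obstruction is an isolated odd cycle. Hamilton cycles under a minimum degree condition were studied by Bollob\'as, Fenner and Frieze \cite{BFF} in graphs, and by Cooper and Frieze \cite{CF,CF2} in digraphs.

For $r\geq3$ the closest result is that of Kahn \cite[Theorem 1.5]{K}. He finds perfect matchings when $m\sim\frac nr\log n$ and all degrees are conditioned to be at least about $\varepsilon\log n$, and he points out that his argument does not work for $\varepsilon=o(1)$. Related conditioned statements appear in work on loose Hamilton cycles by Frieze and P\'erez-Gim\'enez \cite{FPG} and by Le\'on and Liu \cite{LL}. We know of no earlier result that gives a perfect matching in $\hnm{k}$, for fixed $k$, with $m\leq(1-\varepsilon)\frac nr\log n$. Our proof does not use \cite{JKV} or \cite{K}, and \eqref{kahn} follows from Theorem \ref{th1}.

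Among models with a linear number of edges, Cooper, Frieze, Molloy and Reed \cite{CFMR} determined when a random regular hypergraph has a perfect matching. Devlin and Kahn \cite{DK} found perfect fractional matchings in $k$-out hypergraphs.

Krivelevich, Kwan and Sudakov \cite{KKS} obtained the conclusion of Theorem \ref{th3} when $G$ has linear minimum codegree, and Han and Zhao \cite{HZ} when $G$ has minimum degree $\Omega(n^{r-1})$. Such hypergraphs are $\Omega(n)$-coverable by a greedy strategy. We apply Theorem \ref{th3} to a hypergraph with only $O(n)$ edges.

\section{Proof of Theorems \ref{th1}, \ref{th2} and \ref{th3}}
The plan comes from Cooper and Frieze \cite{CF}. They describe the conditioned digraph through truncated Poisson degrees, set aside a subgraph that contains every edge at a vertex of low degree, and show that cherries are the only obstruction there. They then make the structure found in this subgraph uniformly random by relabelling, and finish with the remaining edges. Here Phase 0 splits the edges, and Phase 1 covers the vertices of low degree. Hall's theorem is not available for $r\geq3$, and Phases 2 and 3 prove Theorem \ref{th3} to take its place. The relabelling is central to that proof, where it is revealed one edge at a time.

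Three other ideas are borrowed. Closures like those in Phase 1 are familiar from Shelah and Spencer \cite{SS}. Shrinking a well spread family by adding random elements is the method of \cite{ALWZ,FKNP}, and \cite{MNSZ} gives a second moment version. Fixing over-represented coordinates and charging them to an entropy deficit is a device from communication complexity, see \cite{GPW}.

Put $H=\hnm{k}$, $N=rm$ and $d=N/n$. We may assume that
\[
k+1\leq d\leq2\log n.
\]
Indeed, for $m\geq m_0=\lfloor 2n\log n/r\rfloor$ the conditioning event holds w.h.p., so the result for $m$ follows from the result for $m_0$ by monotonicity.

Let $Z$ be a Poisson variable with parameter $z$, conditioned to be at least $k$, where $z$ is chosen so that $\E Z=d$. Put $p_j=\Pr(Z=j)$. Since $\E Z=z+kp_k$, we have $d-k\leq z\leq d$. Write $d_v$ for the degree of $v$ in $H$, $\Delta$ for the maximum degree, $n_j$ for the number of vertices of degree $j$, and $N_2=\sum_vd_v(d_v-1)$. The next three lemmas are proved in Appendices A, B and C.

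\begin{lemma}\label{deg}
W.h.p. $\sum_ve^{d_v/d}\leq20n$, and $|n_j-np_j|\leq\sqrt{np_j}\log n+\log^2n$ for all $j$.
\end{lemma}
Call such a degree sequence {\em typical}. It has $\Delta=O(\log^2n)$ and $N_2\sim n\E(Z(Z-1))=O(dN)$.

Given the degrees, we use the configuration model. Give each vertex $v$ a set of $d_v$ {\em points}, and split the $N$ points uniformly at random into {\em parts} of size $r$. The partition is {\em simple} if the parts project to distinct $r$-subsets of $[n]$. Conditional on this, they form a uniformly random hypergraph with the given degrees. Two points are {\em joined} if they lie in the same part.

\begin{lemma}\label{pairs}
Fix a typical degree sequence and condition on the partition being simple.
\begin{enumerate}[(a)]
\item If $u\leq N/4$ pairs of points form a forest, then they are all joined with probability at most $(4r/N)^u$.
\item If $u$ is fixed, the pairs are disjoint, and each has its ends at different vertices, then this probability is $(1+o(1))((r-1)/N)^u$.
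\end{enumerate}
\end{lemma}

\begin{lemma}\label{obs}
In the setting of Theorem \ref{th1}, the probability that $H$ has no cherry has the limit in \eqref{main}. In the setting of Theorem \ref{th2}, the probability that $H$ has no odd ring has the stated limit in case (a), and tends to one in case (b).
\end{lemma}
It remains to show that w.h.p. there is no other obstruction.

\subsection{Phase 0}
Let $\kappa=\max\{3,k\}$. Independently, each vertex $v$ selects $\min\{\kappa,d_v\}$ of its edges uniformly at random. Let $G$ consist of all selected edges. Equivalently, we mark $\min\{\kappa,d_v\}$ points of each vertex in advance, and keep the parts that contain a marked point. Let $\SM=\{v:d_v\leq2\}$. These vertices keep all their edges, and every other vertex has degree at least $\kappa$ in $G$.

For $S\subseteq[n]$ let
\[
\rho(S)=\sum_{e\in G}\max\{|e\cap S|-1,0\}.
\]
Let $I(S)$ be the bipartite incidence graph between $S$ and the edges of $G$ that have at least two vertices in $S$. Call $S$ {\em connected} if $I(S)$ is connected. In that case $I(S)$ has $\rho(S)-|S|+1$ independent cycles.

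\begin{lemma}\label{sparse}
There is $\gamma=\gamma(r,k)\in(0,1/(2r))$ such that if $d$ exceeds a constant depending on $r,k$, then w.h.p.
\begin{enumerate}[(a)]
\item $|\SM|\leq\gamma n/100$.
\item $\rho(S)\leq\frac{41}{40}|S|$ whenever $|S|\leq\gamma n$.
\item Every connected $S$ with $|S|\leq\gamma n$ and $|S\cap\SM|\geq|S|/20$ has $\rho(S)\leq|S|$. If $d\geq0.4\log n$, then every such $S$ has $\rho(S)=|S|-1$ and $|S\cap\SM|\leq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a typical degree sequence and put $\sigma=|\SM|/n$.

(a) For large $d$ we have $p_1+p_2\leq e^{-0.9d}$, and so $\sigma\leq2e^{-0.9d}+4n^{-1}\log^2n\leq e^{-d/3}$. This gives (a). It also gives $\sigma\leq n^{-0.35}$ when $d\geq0.4\log n$.

(b) Let $|S|=t\leq\gamma n$, $u=\lfloor41t/40\rfloor+1$ and $w=4r(t/n)\log(20n/t)$. By Jensen's inequality, $S$ has at most $dt\log(20n/t)=wN/(4r)$ points. If $\gamma$ is small in terms of $r$ and $k$, then $w\leq1$ and
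\[
\Pr(\rho(S)\geq u)\leq\sum_{h\leq u}\frac{(2r\kappa nw)^h}{h!}\,w^u\leq\brac{\frac{2er\kappa nw^2}{u}}^u\leq\brac{\frac tn}^{0.99u}.
\]
{\bf Explanation:} there are $h\leq u$ edges of $G$ with $j_1,\ldots,j_h\geq2$ vertices in $S$ and $\sum(j_i-1)\geq u$. In each of these parts, take the star from a marked point to the other points that belong to $S$. We apply Lemma \ref{pairs}(a) to these disjoint stars. With weight $4r/N$ for each pair, the possible stars with $j$ points in $S$ have total weight at most $\kappa tw^{j-1}+\kappa nw^j\leq2\kappa nw\cdot w^{j-1}$. The two terms correspond to a centre inside and outside $S$. There are at most $r^h$ choices for the $j_i$.

So (b) fails with probability at most $\sum_{t\leq\gamma n}(e(t/n)^{0.01})^t=o(1)$.

(c) Let $t\leq\gamma n$ and $i\in\{0,1,2\}$. The expected number of connected $t$-sets $S$ with $|S\cap\SM|\geq j$ and $\rho(S)\geq t-1+i$ is at most
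\begin{equation}\label{trees}
8^t(4d)^{2t}(20n)^t\sigma^j(t\Delta)^{2i}\brac{\frac{4r}N}^{t-1+i}\leq n(Ad^2)^t\sigma^j\brac{\frac{4rt^2\Delta^2}n}^i,
\end{equation}
where $A$ depends only on $r$.

{\bf Explanation:} $S$ has a spanning tree whose edges are joined pairs of points. Root it, and order the children of each vertex $v$ according to the point of $v$ that they use. There are at most $4^t$ plane trees, and at most $2^t$ choices of $j$ nodes to lie in $\SM$. If $v$ is placed at a node with $a$ children, then its points can be chosen in at most $d_v\binom{d_v+a-1}a\leq(4d)^{a+1}e^{d_v/d}$ ways. Here we used $\binom{d_v+a-1}ax^a\leq(1-x)^{-d_v}$ with $x=1/(4d)$. The sum of $e^{d_v/d}$ is at most $20n$ over all vertices, and at most $20\sigma n$ over $\SM$. Finally, $\rho(S)\geq t-1+i$ lets us add $i$ further joined pairs and still have a forest on the points.

For large $d$ we have $Ad^2\sigma^{1/20}\leq1/2$. Summing \eqref{trees} over $t$, with $j=\lceil t/20\rceil$ and $i=2$, proves the first claim. If $d\geq0.4\log n$ then $Ad^2\sigma^{1/20}\leq n^{-1/60}$, which rules out $t>60$. For $t\leq60$, the bound \eqref{trees} is $o(1)$ both for $(j,i)=(3,0)$ and for $(j,i)=(1,1)$.
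\end{proof}

The edges outside $G$ supply the random edges for Theorem \ref{th3}.

\begin{lemma}\label{rest}
There is $\beta=\beta(r,k)>0$ with the following property. Let $m\geq2\kappa n$, condition on all the selections, and fix $V'\subseteq[n]\setminus\SM$ with $|V'|\geq n/2$. Then $H$ can be coupled with $\lfloor\beta m\rfloor$ independent uniformly random $r$-subsets of $V'$ so that w.h.p. it contains them all.
\end{lemma}
\begin{proof}
The hypergraph $H\setminus G$ can be any set of $m'=m-|G|\geq m/2$ edges that avoid $\SM$ and are not in $G$. Its probability is proportional to $\prod_{v\notin\SM}\binom{d_v}{\kappa}^{-1}$. List its edges in random order as $e_1,\ldots,e_{m'}$, and condition on $e_1,\ldots,e_{i-1}$. Call an $r$-set $e\subseteq V'$ {\em new} if it is not in $G\cup\{e_1,\ldots,e_{i-1}\}$. For a new $e$, let $p=\Pr(e_i=e)$.

By symmetry, $\Pr(e\in H)\leq mp$. In an outcome with $e\notin H$, replacing $e_i$ by $e$ gives an outcome at least $(\kappa+1)^{-r}$ times as likely, and each outcome is obtained at most $n^r$ times. Hence $\Pr(e\notin H)\leq(\kappa+1)^rn^rp$. Adding the two bounds gives $p\geq q:=4\beta/\binom{|V'|}r$, for a constant $\beta\in(0,1/4]$.

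We can therefore define $Y_i$ so that, given the past, it equals each $r$-subset of $V'$ with probability $q$ and is blank otherwise, and so that it equals a new set $e$ only when $e_i=e$. The $Y_i$ are independent, and those that are not blank lie in $H$. W.h.p. there are at least $\beta m$ of these.
\end{proof}

\subsection{Phase 1}
An {\em exact cover} of $T\subseteq[n]$ is a set of edges of $G$, each meeting $T$, such that every vertex of $T$ lies in exactly one of them. These edges may overlap outside $T$.

Fix an exact cover $M$ of $T$. A set $S$ disjoint from $T$ is {\em critical} if no exact cover of $T\cup S$ contains $M$, and $S$ is minimal with this property. An edge is {\em inner} if it has at least two vertices in $T\cup S$. The other edges at a vertex of $S$ are {\em private} to it. A vertex of $S\setminus\SM$ is {\em plain} if it lies in exactly two inner edges, each of which misses $T$ and has exactly two vertices in $S$.

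\begin{lemma}\label{crit}
Let $S$ be critical.
\begin{enumerate}[(a)]
\item A vertex of $S$ that has a private edge lies in at least two inner edges.
\item No inner edge contains two plain vertices.
\item $\rho(T\cup S)-\rho(T)\geq\frac{13}{12}|S\setminus\SM|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose that $v$ is a counterexample. Extend $M$ to an exact cover of $T\cup S\setminus\{v\}$. This covers $v$ at most once. Adding a private edge if necessary gives an exact cover of $T\cup S$, a contradiction.

(b) Suppose that $e$ contains plain vertices $v,v'$. Extend $M$ to an exact cover of $T\cup S\setminus\{v,v'\}$. This does not use $e$, so it covers each of $v,v'$ at most once. Both vertices have degree at least three and hence have private edges, which gives the same contradiction.

(c) Let each inner edge $e$ give each vertex of $e\cap S$ a charge of $1$ if $e$ meets $T$, and of $1-1/|e\cap S|$ otherwise. The total charge is $\rho(T\cup S)-\rho(T)$. Next let each plain vertex take $1/24$ from the other vertex of $S$ in each of its inner edges. By (b), a plain vertex ends with $13/12$, and no charge is negative. By (a), any other vertex of $S\setminus\SM$ lies in at least two inner edges. It ends with at least $\frac12+\frac23-\frac2{24}=\frac{13}{12}$ if there are exactly two, and with at least $3(\frac12-\frac1{24})$ otherwise.
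\end{proof}

\begin{lemma}\label{game}
Assume the conclusions of Lemma \ref{sparse}. Suppose that either $k=1$, $d\geq0.4\log n$ and $H$ has no cherry, or $k\geq2$ and $H$ has no odd ring. Then $G$ has a matching $M_0$ with $\SM\subseteq V(M_0)$ and $|V(M_0)|\leq n/2$ such that $G-V(M_0)$ is $(\gamma n/100)$-coverable.
\end{lemma}
\begin{proof}
We first show that every set of at most $\gamma n$ vertices has an exact cover. Otherwise there is a critical set $S$ for $T=M=\emptyset$ with $|S|\leq\gamma n$. It is connected, by minimality. Lemmas \ref{sparse}(b) and \ref{crit}(c) give $|S\cap\SM|\geq|S|/20$, so Lemma \ref{sparse}(c) applies. By Lemma \ref{crit}(a), $I(S)$ has no isolated node, and its leaves are vertices of degree one in $H$.

{\bf Case 1: $k=1$.} Here $I(S)$ is a tree and $|S\cap\SM|\leq2$. So $I(S)$ is a path between two vertices of degree one, and all other vertices of $S$ are plain. By Lemma \ref{crit}(b) there are at most two inner edges. A single inner edge is an exact cover, and two form a cherry. Both are excluded.

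{\bf Case 2: $k\geq2$.} Here $I(S)$ has no leaf and at most one cycle, so it is a cycle. If $|S|$ is even, alternate inner edges form an exact cover. If $|S|$ is odd and some vertex has a private edge, we use that edge and cover the rest of $S$ by alternate inner edges. Otherwise $S$ is an odd ring. All three are excluded.

Now put $\phi(T)=\rho(T)-\frac{21}{20}|T|$. For $|X|\leq\gamma n$, let $cl(X)$ be a set that maximises $\phi$ among the supersets of $X$ of size at most $\gamma n$. Let $T_0=cl(\SM)$. When the adversary names $v_i$, where $i\leq\gamma n/100$, let $T_i=cl(T_{i-1}\cup\{v_i\})$. Adding a vertex lowers $\phi$ by at most $21/20$. So, by Lemma \ref{sparse}(b),
\[
-\tfrac{21}{20}(|\SM|+i)\leq\phi(T_i)\leq-\tfrac1{40}|T_i|.
\]
Thus $|T_i|\leq0.84\gamma n$, and all these sets are defined.

Every exact cover of $T_i$ extends to any superset of size at most $\gamma n$. Indeed, a critical set $S$ would miss $\SM$, and Lemma \ref{crit}(c) would give $\phi(T_i\cup S)>\phi(T_i)$. Applying this to the sets $T_i\cup\{v\}$ shows that every exact cover of $T_i$ is a matching.

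Let $M_0$ be an exact cover of $T_0$. It covers at most $r\gamma n\leq n/2$ vertices. In round $i$, extend $M_{i-1}$ to an exact cover $M_i$ of $T_i$, and answer with the edge of $M_i$ that contains $v_i$. These answers form a matching disjoint from $V(M_0)$.
\end{proof}

Choose $M_0$ as a function of $G$, and apply Lemma \ref{rest} to $V'=[n]\setminus V(M_0)$. Note that $r$ divides $|V'|$. The constants $\beta$ and $\gamma$ do not depend on $d$, so $\lfloor\beta m\rfloor\geq C(r,\gamma/100)n$ once $d$ is large. Theorem \ref{th3} then gives a perfect matching of $H[V']$ w.h.p., and we add $M_0$ to it. In view of Lemma \ref{obs}, this reduces Theorems \ref{th1} and \ref{th2} to Theorem \ref{th3}.

\subsection{Phase 2}
From now on $G$ is any $\varepsilon n$-coverable hypergraph on $[n]$, with a fixed strategy for the player. Let $\pi$ be a uniformly random permutation of $[n]$. By symmetry it suffices to prove Theorem \ref{th3} for $\pi(G)$. We generate the random edges by independent {\em draws} from the uniform distribution on $\Omega=[n]^r$. Let $\Gamma$ be the hypergraph formed by the draws so far, ignoring those with a repeated vertex.

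We keep many nearly perfect matchings of $\Gamma$ at once, and measure how close to uniform their uncovered vertices, or {\em holes}, are. Further draws reduce the number of holes. A vertex that is a hole too often is covered by an edge of $\pi(G)$. The other vertices of that edge are random, so they can usually be taken to be holes at little cost.

Choose $\eta>0$ small in terms of $r,\varepsilon$, and then $\alpha>0$ small in terms of $r,\eta$. Put
\[
\lambda=\log(1/\alpha),\qquad\Lambda=\frac{\lambda}{2000r},\qquad\tau=\frac1{34r\lambda},\qquad C=\frac{\alpha^{-15}}r.
\]
A {\em state} consists of a partition $[n]=U\cup B\cup R$ and an integer $s$. The set $U$ is the image under $\pi$ of the vertices covered by the player, and $\pi^{-1}$ has been revealed only on $U$. The vertices of $B$ are waiting to be covered by the player. Define
\[
\cF=\{x\in R^s:\ x\text{ has distinct entries and }\Gamma[R\setminus x]\text{ has a perfect matching}\},
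\]
\[
t=s/r,\qquad D=\log(n^s/|\cF|)\geq0,\qquad Q=D+\Lambda|B|.
\]
The family $\cF$ is invariant under permuting entries, and it will always be non-empty. We use three kinds of move. Primes refer to the state after a move.

\begin{lemma}[Covering move]\label{cover}
Suppose that $B\neq\emptyset$, $t\geq r$, $D\leq3\eta t$, and at most $Cn$ draws have been made. Then one round of the game leads to a state with $t-1\leq t'\leq t$ and $Q'\leq Q+X-1$, where $X$ is a random variable with $\E(e^{\tau X}\mid\text{the past})\leq1$.
\end{lemma}
\begin{proof}
Since $|\cF|\leq|R|^s$, we have $|R|\geq ne^{-D/s}\geq(1-\eta)n$. So at most $\eta n/r$ rounds have been played, and another is available. Take $v\in B$, reveal $\pi^{-1}(v)$, and name it in the game. Reveal the images $y=(y_1,\ldots,y_{r-1})$ of the other vertices of the answer. Then $y$ is uniform among the tuples of distinct vertices outside $U\cup\{v\}$, and there are at least $n^{r-1}/2$ of these. We move $v$ and the $y_i$ to $U$. Call $y$ {\em good} if at least $|\cF|/(2n^{r-1})$ members of $\cF$ begin with $y$.

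{\bf Case 1: $y$ is good.} We reduce $s$ by $r-1$. Then $D'\leq D+\log2$ and $|B'|=|B|-1$.

{\bf Case 2: $y$ is not good.} We move the $y_i$ one at a time, updating $\cF$ as we go. If $y_i\in B$ there is no cost, so let $y_i\in R$. If at least half the members of $\cF$ contain $y_i$, then a fraction at least $1/(2s)\geq1/(2n)$ begin with it. We then reduce $s$ by one, and $D$ grows by at most $\log2$. Otherwise at least half the members $x$ have $y_i$ covered in a perfect matching of $\Gamma[R\setminus x]$. Some edge $e$ at $y_i$ is then used for at least $|\cF|/(2\deg_\Gamma(y_i))$ of them. We move $e\setminus\{y_i\}$ from $R$ to $B$ and keep $s$ unchanged, and $D$ grows by at most $\log(2\deg_\Gamma(y_i))$.

We may therefore take
\[
X=2-\Lambda+L\cdot1_{\{y\text{ is not good}\}},\qquad L=\sum_{i=1}^{r-1}\big(\log(2+2\deg_\Gamma(y_i))+r\Lambda\big).
\]
Consider the first $r-1$ entries of a uniform member of $\cF$ before the move. By symmetry and subadditivity of entropy, their relative entropy with respect to the uniform law on $[n]^{r-1}$ is at most $D/\lfloor s/(r-1)\rfloor\leq D/t\leq3\eta$. By Pinsker's inequality, the two laws are within total variation distance $\sqrt{3\eta/2}$. Hence at most $\sqrt{6\eta}\,n^{r-1}$ tuples are not good, and $\Pr(y\text{ is not good})\leq5\sqrt\eta$.

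Next, $\E\deg_\Gamma(y_i)\leq2rC=2e^{15\lambda}$. The inequality of arithmetic and geometric means gives $\E e^{L/r}\leq\E e^{L/(r-1)}\leq e^{17\lambda}$. So $\E e^{2\tau L}\leq e$, by Jensen's inequality. Using Cauchy--Schwarz and $\Lambda\geq4$,
\[
\E e^{\tau X}\leq e^{-\tau\Lambda/2}\brac{1+\sqrt{5e}\,\eta^{1/4}}\leq1.
\]
The last step holds for small $\eta$, because $\tau\Lambda$ depends only on $r$.
\end{proof}

The other two moves are made when $B=\emptyset$. Then $t$ is an integer. Grouping entries into {\em blocks} of $r$, we regard $\cF$ as a subset of $\Omega^t$. Expectations of functions on powers of $\Omega$ refer to the uniform measure, and $\|f\|^2=\E f^2$. For $I\subseteq[t]$, let $f_I$ be the function of $x_I$ obtained by averaging $f$ over the other blocks. Put $f=e^D1_{\cF}$, so that $\E f=1$.

A {\em $K$-step} is a run of draws whose length, given the past, has mean at most $2K^7$ and second moment at most $8K^{14}$. Here $K\geq4$ is an integer.

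\begin{lemma}[Fixing move]\label{fix}
Suppose that $B=\emptyset$, $a\geq2/K$ and $\|f_I\|^2>2e^{a|I|}$. Then at most $|I|$ $K$-steps lead to a state in which, for some $g\geq a|I|$,
\[
t'=t-|I|,\qquad D'\leq D-g,\qquad|B'|\leq3rg/\log K.
\]
\end{lemma}
\begin{proof}
Let $h=f_I^2$ where $f_I\geq e^{a|I|}$, and $h=0$ elsewhere. Then $\E h\geq\|f_I\|^2-e^{a|I|}\geq1$. We choose the blocks $x_i$, $i\in I$, in turn. Let $\mu$ be the mean of $h$ given the choices so far, and let $\mu(w)$ be its mean given also that $x_i=w$.

If $\mu(w)\geq K\mu$ for some $w$, we choose this $w$ and put $i$ in a set $J$. Otherwise $\mu(w)\geq(1-1/K)\mu$ for at least a fraction $K^{-2}$ of all $w$. We then draw until such a $w$ appears, and choose it. This is a $K$-step.

At the end $h(x_I)\geq K^{|J|}(1-1/K)^{|I|}>0$. So $g=\log f_I(x_I)$ satisfies $g\geq a|I|$ and
\[
|J|\log K\leq2g+2|I|/K\leq3g.
\]
Move the vertices of $x_J$ from $R$ to $B$. The blocks indexed by $I\setminus J$ are now edges of $\Gamma$. So the new family contains all $e^{g-D}|\Omega|^{t-|I|}$ completions of $x_I$ to a member of the old one.
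\end{proof}

\begin{lemma}[Projection move]\label{proj}
Suppose that $B=\emptyset$ and that $[t]$ is partitioned into $Y$ and $W$. Put
\[
\Psi_W(f)=\sum_{J\subseteq W}K^{-|J|}\|f_{Y\cup J}\|^2.
\]
Then at most $|W|$ $K$-steps lead to a state with $t'=|Y|$ and
\[
D'+\frac{\log K}r|B'|\leq\log\Psi_W(f)+\frac{4t}K.
\]
\end{lemma}
\begin{proof}
We remove the elements of $W$ one at a time, keeping a non-negative function $f$ of mean one on $\Omega^{Y\cup W}$. Let $i\in W$ and $W'=W\setminus\{i\}$. Let $f^w$ be the restriction of $f$ to $x_i=w$, and put $\mu(w)=\E f^w$ and $\bar f=\E_wf^w$. Splitting the sum according to whether $i\in J$ gives
\begin{equation}\label{split}
\Psi:=\Psi_W(f)=\Psi_{W'}(\bar f)+K^{-1}\E_w\Psi_{W'}(f^w).
\end{equation}

{\bf Case 1: $\E_w\mu(w)^2\geq K^2$.} By \eqref{split}, some $w$ with $\mu(w)>0$ has $\Psi_{W'}(f^w)/\mu(w)^2\leq\Psi/K$. We fix $x_i=w$ and replace $f$ by $f^w/\mu(w)$.

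{\bf Case 2: $\E_w\mu(w)^2<K^2$.} Make a batch of $K^6$ draws $w$. Let $\hat f$ be the average of the functions $f^w$, and $\hat\mu$ the average of the numbers $\mu(w)$. Since $\Psi_{W'}$ is a quadratic form, the expectation of $\Psi_{W'}(\hat f)$ over the batch is
\[
(1-K^{-6})\Psi_{W'}(\bar f)+K^{-6}\E_w\Psi_{W'}(f^w)\leq\Psi.
\]
By Markov's inequality, $\Psi_{W'}(\hat f)\leq(1+1/K)\Psi$ with probability at least $1/(K+1)$. By Chebyshev's inequality, $\hat\mu\geq1-1/K$ with probability at least $1-K^{-2}$. So both hold with probability at least $1/(2K)$. We take fresh batches until they do, which is a $K$-step, and replace $f$ by $\hat f/\hat\mu$. This multiplies $\Psi$ by at most $(1+1/K)(1-1/K)^{-2}\leq e^{4/K}$.

Suppose that Case 1 occurs $j$ times, and let $\Psi_0$ be the initial value of $\Psi$. The final function on $\Omega^Y$ has mean one and $\|f\|^2\leq\Psi_0e^{4t/K}K^{-j}$. By Cauchy--Schwarz, its support has density at least $1/\|f\|^2$. Each point of the support extends to a member of the old family whose other blocks are the $j$ fixed blocks and edges of $\Gamma$. So after we move the $rj$ vertices of the fixed blocks from $R$ to $B$, the new family contains the support.
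\end{proof}

\subsection{Elimination of Holes}
We start with $U=B=\emptyset$ and $s=n$, so that $\cF$ consists of all orderings of $[n]$. For $u=r|I|$ we then have
\[
\log\|f_I\|^2=-\sum_{i<u}\log(1-i/n)\leq-n\int_0^{u/n}\log(1-x)\,dx\leq u^2/n.
\]
We open with a projection move, taking $|Y|=t_1=\lfloor\alpha n\rfloor$ and $K=K_0=\lceil\alpha^{-2}\rceil$. Since $r^2(t_1+|J|)^2/n\leq2r^2\alpha t_1+2r|J|$ and $r\Lambda\leq\log K_0$, the resulting state has
\begin{equation}\label{start}
Q\leq2r^2\alpha t_1+(e^{2r}+4)\alpha^2n\leq\eta t_1.
\end{equation}

The remaining moves are grouped into stages. For $j\geq1$ define
\[
u_j=\min\{t_j,n/t_j\},\qquad K_j=\lfloor u_j^{1/8}\rfloor,\qquad t_{j+1}=\lceil t_j/\sqrt{K_j}\rceil,
\]
stopping at the first index $\ell$ with $t_\ell\leq\sqrt{\log n}$. For $j<\ell$ and large $n$ we have
\[
u_j\geq1/\alpha,\qquad K_j\geq u_j^{1/9},\qquad t_j^{15/16}\leq t_{j+1}\leq t_ju_j^{-1/20}.
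\]
In particular $t_\ell\to\infty$. While $t_j\geq\sqrt n$, each step multiplies $\log(n/t_j)$ by at least $21/20$. Afterwards each step multiplies $\log t_j$ by at most $19/20$. Hence $\sum_{j<\ell}1/\log K_j\leq189/\lambda+o(1)$. Put
\[
\xi_j=\frac{r\Lambda}{\log K_j},\qquad\eta_1=\eta,\qquad a_j=(1+4\xi_j)\eta_j,\qquad\eta_{j+1}=(1+5\xi_j)\eta_j.
\]
Then $1/\log K_j\leq\xi_j\leq1/200$ and $\sum_j\xi_j\leq1/10$. So $\eta_\ell\leq2\eta$.

Stage $j$, for $1\leq j<\ell$, repeats the following rule as long as $t>t_{j+1}$.
\begin{enumerate}[(i)]
\item If $B\neq\emptyset$, make a covering move.
\item Otherwise, if $\|f_I\|^2>2e^{a_j|I|}$ for some $I$, make a fixing move with $a=a_j$ and $K=K_j$.
\item Otherwise, make a projection move with $|Y|=t_{j+1}$ and $K=K_j$.
\end{enumerate}
Every move enlarges $U$ or reduces $t$, so the stage ends. Phase 3 will count as stage $\ell$. We {\em abandon} the process if it uses more than $Cn$ draws. We also abandon it if, in some stage $j\leq\ell$, the sum of the variables $X$ from the covering moves made so far in that stage exceeds $\sqrt{t_j}$.

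\begin{lemma}\label{stages}
Unless the process has been abandoned, the hypotheses of each move in stages $1,\ldots,\ell-1$ hold, and each stage $j\leq\ell$ begins with $t_j^{3/4}\leq t\leq t_j$ and $Q\leq\eta_jt$.
\end{lemma}
\begin{proof}
For $j=1$ the bounds follow from \eqref{start}. Assume them for some $j<\ell$. We show that after every covering or fixing move of stage $j$,
\begin{equation}\label{inv}
t\geq t_j^{3/4}\quad\text{and}\quad Q\leq\eta_jt+\sqrt{t_j}\leq(1+\xi_j)\eta_jt.
\end{equation}
The last inequality follows from the first, since $\xi_j\geq1/\log t_j$ and $t_j\to\infty$. Note that \eqref{inv} implies the hypotheses of Lemma \ref{cover} on $t$ and $D$. Also $a_j\geq\eta\geq2/K_j$, as Lemma \ref{fix} requires.

A covering move increases $Q-\eta_jt$ by at most $X$. A fixing move reduces $Q$ by at least
\[
(1-3\xi_j)g\geq(1-3\xi_j)a_j|I|\geq\eta_j|I|,
\]
so it does not increase $Q-\eta_jt$. This proves that $Q\leq\eta_jt+\sqrt{t_j}$.

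Before each move $t>t_j^{15/16}$. A covering move reduces $t$ by at most one. In a fixing move, $a_j|I|\leq g\leq D\leq(1+\xi_j)\eta_jt$. So $|I|\leq(1-2\xi_j)t$ and $t'\geq2\xi_jt_j^{15/16}\geq t_j^{3/4}$. This proves \eqref{inv}, and hence the bounds for stage $j+1$ if no projection move is made.

If a projection move is made, then $\|f_I\|^2\leq2e^{a_j|I|}$ for every $I$. So
\[
\Psi_W(f)\leq2e^{a_jt_{j+1}}(1+3/K_j)^{t_j}.
\]
As $r\Lambda\leq\log K_j$, the stage ends with $t=t_{j+1}$ and
\[
Q\leq a_jt_{j+1}+1+7t_j/K_j\leq(a_j+8/\sqrt{K_j})\,t_{j+1}\leq\eta_{j+1}t_{j+1}.
\]
Here we used $8/\sqrt{K_j}\leq\eta/\log K_j\leq\eta_j\xi_j$, which holds because $K_j\geq\alpha^{-1/9}$.
\end{proof}

\subsection{Phase 3. Completing the perfect matching}
Let $t^*\in[t_\ell^{3/4},t_\ell]$ be the current value of $t$, so that $Q\leq2\eta t^*$. We make covering moves until $B=\emptyset$. Unless the process is abandoned, after $h$ of them we have
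\[
Q+h\leq2\eta t^*+\sqrt{t_\ell}\leq\tfrac52\eta t^*.
\]
Since $Q\geq0$, this gives $t\geq t^*-h\geq\frac56t^*$ and $D\leq3\eta t$. So Lemma \ref{cover} continues to apply, and we reach a state with $B=\emptyset$ and $D\leq t\leq\sqrt{\log n}$.

Now make draws in batches of $t$ until a batch forms a member of $\cF$. The expected number of these draws is at most $te^D=o(n)$. At that point $\Gamma[R]$ has a perfect matching. Together with the image of the player's matching, it is a perfect matching of $\pi(G)\cup\Gamma$.

It remains to show that the process is unlikely to be abandoned. Within a stage, $\exp(\tau\sum X)$ is a non-negative supermartingale, by Lemma \ref{cover}. By the maximal inequality, the probability that one of the sums exceeds its limit is at most $\sum_{j\leq\ell}e^{-\tau\sqrt{t_j}}$. This is $o(1)$, since the $t_j$ are distinct integers and $t_\ell\to\infty$.

A move with $h$ $K$-steps reduces $t$ by at least $h$. So there are at most $n/r$ such steps in all, and at most $t_j$ in stage $j$. Their conditional mean lengths add up to at most
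\[
\frac{2K_0^7n}r+2\sum_{j<\ell}K_j^7t_j\leq\frac{2K_0^7n}r+2n\sum_{j<\ell}\brac{\frac{t_j}n}^{1/8}\leq\frac{Cn}2.
\]
Since every $K_j\leq n^{1/16}$, their conditional variances add up to $O(n^{15/8})$. By Chebyshev's inequality, w.h.p. the process uses at most $Cn/2+o(n)$ draws. All these estimates are uniform in $G$. This proves Theorem \ref{th3}, and with it Theorems \ref{th1} and \ref{th2}.

\section{Conclusion}
We have not found the least $d_0$ for which Theorem \ref{th2} holds. It must grow exponentially with $r$. Indeed, the expected number of perfect matchings in the configuration model is at most $d^n\binom m{n/r}/\binom Nn$, which is exponentially small for fixed $d$ with $k+1\leq d<2^{r-1}$. The exact threshold for $k\geq2$ is the main question left open here.

Our moves inspect the whole family $\cF$, so they do not give an efficient algorithm. It would also be interesting to know the analogue of Theorem \ref{th1} for loose Hamilton cycles.

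\section*{Appendix A: Proof of Lemma \ref{deg}}
Let $P(\mathbf d)$ be the probability that the partition for the degree sequence $\mathbf d$ is simple. Using switchings, Blinovsky and Greenhill \cite[Theorem 1.1]{BG} proved that if $r\geq3$ is fixed, $N\to\infty$, $\Delta\geq2$ and $\Delta^3=o(N)$, then
\begin{equation}\label{BG}
P(\mathbf d)=\exp\brac{-\frac{(r-1)N_2}{2N}+O\brac{\frac{\Delta^3}N}}.
\end{equation}
In particular $P(\mathbf d)=n^{-O(1)}$ for typical $\mathbf d$. The number of hypergraphs with degree sequence $\mathbf d$ is proportional to $P(\mathbf d)/\prod_vd_v!$. So, as in \cite{AFP,CF}, the degrees of $H$ are independent copies $Z_1,\ldots,Z_n$ of $Z$, conditioned on having sum $N$ and then reweighted by $P$. It therefore suffices to show that $(Z_v)$ is typical with probability $1-n^{-\omega(1)}$, and that $\Pr(\sum_vZ_v=N)\geq1/n$.

Comparing likelihood ratios shows that $Z-k$ is stochastically dominated by a Poisson variable of mean $z$. Hence
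\[
\E e^{Z/d}\leq\exp\big(k/d+z(e^{1/d}-1)\big)\leq e^e<16
\]
and $\Pr(Z>d\log n/10)=n^{-\omega(1)}$. Hoeffding's inequality for the variables $\min\{e^{Z_v/d},n^{1/10}\}$ now gives the first condition of the lemma. The Chernoff bound gives the second for $j\leq\log^2n$. For larger $j$ we have $np_j\leq1$, and these values are all absent with probability $1-n^{-\omega(1)}$.

The variance of $Z$ is bounded away from zero, as $z\geq1$, and $\E Z^3=O(\log^3n)$. So the central limit theorem applies to $\sum_vZ_v$, whose standard deviation is $b=O(\sqrt n\log n)$. Each of the intervals $[N-b,N]$ and $[N,N+b]$ thus contains a value of probability at least $1/(4b+4)\geq1/n$. The law of $Z$ is log-concave, so the law of the sum is log-concave and hence unimodal. The value $N$ therefore also has probability at least $1/n$. \qed

\section*{Appendix B: Proof of Lemma \ref{pairs}}
Let $\mathcal E$ be the event that all $u$ pairs are joined. We first work without conditioning. Place the points one at a time into random empty positions in $m$ boxes of size $r$, with each point of the rooted forest placed after its parent. This gives $\Pr(\mathcal E)\leq((r-1)/(N-2u))^u\leq(2r/N)^u$ in (a), and $\Pr(\mathcal E)\sim((r-1)/N)^u$ in (b).

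(a) If $u>\log^2n$ then $1/P(\mathbf d)\leq2^u$ and we are done. Otherwise, condition on $\mathcal E$ and on the parts that contain the pairs. The other parts form a random partition for a degree sequence $\mathbf d'$, whose value of $N_2/N$ differs from that of $\mathbf d$ by $o(1)$. By \eqref{BG}, $P(\mathbf d')\sim P(\mathbf d)$. So $\Pr(\text{simple}\mid\mathcal E)\leq(1+o(1))P(\mathbf d)$, and (a) follows from Bayes' rule.

(b) Given $\mathcal E$, w.h.p. the pairs lie in distinct parts whose other points belong to distinct further vertices. As $r\geq3$, these parts then project to distinct $r$-sets. The rest of the partition is simple with probability $P(\mathbf d')\sim P(\mathbf d)$. Given this, it repeats one of those $r$-sets with probability $O(\Delta^2/N)$, by the argument for (a) applied to $\mathbf d'$. So $\Pr(\text{simple}\mid\mathcal E)\sim P(\mathbf d)$, which gives (b). \qed

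\section*{Appendix C: Proof of Lemma \ref{obs}}
Fix a typical degree sequence and condition on the partition being simple.

{\bf Cherries.} Let $k=1$. A {\em candidate} is an unordered pair $\{\{p,y\},\{p',y'\}\}$, where $p,p'$ are distinct points of one vertex, the {\em centre}, and $y,y'$ are the points of two vertices of degree one. Let $X$ count the candidates in which both pairs are joined. Then $H$ has a cherry if and only if $X>0$.

If $d>0.6\log n$ then $n_1\leq n^{0.41}$, and so $\E X=O(n_1^2/n)=o(1)$. Assume that $d\leq0.6\log n$. Then $n_1\sim nde^{-z}\geq n^{0.4}$ and $N_2\sim nzd$. Lemma \ref{pairs}(b) gives
\[
\mu:=\E X\sim\frac{N_2}2\brac{\frac{(r-1)n_1}N}^2\sim\frac{(r-1)^2}2\,nzde^{-2z}.
\]
Note that $\mu=\Theta(n_1^2/n)$, and that $z=d-o(1)$ when $d\to\infty$. So in the three cases of \eqref{main}, $\mu$ tends to $\infty$, to $(r-1)^2e^{-c}/8$ and to $0$ respectively.

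We claim that $\E(X)_j\sim\mu^j$ for fixed $j$ when $\mu$ is bounded away from zero. Chebyshev's inequality then settles the first case, and the method of moments settles the second. By Lemma \ref{pairs}(b), the $j$-tuples of candidates with no shared point contribute $(1+o(1))\mu^j$.

Split any other $j$-tuple into clusters, connected through shared points. Consider a cluster of at least two candidates, with $i$ vertices of degree one and $l$ centres. Its pairs contain a forest of size $i+l-1$. If $i=2$, then simplicity forces $l\geq2$, and the pairs form a forest of size $2l$. In either case, Lemma \ref{pairs}(a) shows that the choices for this cluster contribute a factor of at most $n^{o(1)}n_1^3/n^2\leq n^{-1/3}\mu^2$. A cluster with one candidate contributes a factor $O(\mu)$. So these tuples contribute $o(\mu^j)$, as claimed.

{\bf Rings.} There are no rings if $k\geq3$, so let $k=2$. Let $X_j$ count the rings of length $j$. Simplicity gives $X_1=0$. For $j\geq3$ there are $(n_2)_j2^j/(2j)$ possible rings, each consisting of $j$ disjoint pairs of points. Since $n_2\leq n\leq N/4$ for large $d$, Lemma \ref{pairs}(a) gives
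\begin{equation}\label{tail}
\E X_j\leq(8rn_2/N)^j\leq(8r/d)^j.
\end{equation}
So if $d\to\infty$ then w.h.p. there is no odd ring.

If $d$ converges then $2(r-1)n_2/N\to\theta$, and Lemma \ref{pairs}(b) gives $\E X_j\to\theta^j/(2j)$. If distinct rings share a vertex, then the joined pairs in their union contain a forest with more pairs than the union has vertices. For bounded lengths, the expected number of such unions is $O(1/n)$. By the method of moments, the $X_j$ are asymptotically independent Poisson variables. The bound \eqref{tail} controls large $j$, so the probability of no odd ring tends to
\[
\exp\brac{-\sum_{j\geq3\text{ odd}}\frac{\theta^j}{2j}}=e^{\theta/2}\brac{\frac{1-\theta}{1+\theta}}^{1/4}.
\]
This proves the lemma. \qed

\end{document}
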